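\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\frakm}{{\mathfrak m}}
\newcommand{\bfA}{{\mathbf A}}
\newcommand{\bfa}{{\mathbf a}}
\newcommand{\bfb}{{\mathbf b}}
\newcommand{\bfe}{{\mathbf e}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\Ext}{{\mathrm{Ext}}}
\newcommand{\Spec}{{\mathrm{Spec}}}
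\newcommand{\Tr}{{\mathrm{Tr}}}
\newcommand{\ur}{{\mathrm{ur}}}
\newcommand{\id}{{\mathrm{id}}}

\begin{document}
\title{Emerton--Gee stacks of close local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ and $K'$ be $n$-close local fields of residue characteristic $p$. We first show that Deligne's isomorphism between their truncated Galois groups is algebraic for $p$-adic coefficients: for every $r<n$, it is induced by an isomorphism between the closed substacks of depth at most $r$ of their Emerton--Gee stacks. In particular, the stack of \'etale $\varphi$-modules over $\bF_q((u))$ is a union of closed substacks of Emerton--Gee stacks of $p$-adic fields. Then we use the same method to determine, in every rank, all the tame points of the irreducible components labelled by regular Serre weights, when the ramification index is at least $p$.
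\end{abstract}

\tableofcontents

\section{Introduction}

Two local fields $K$ and $K'$ of residue characteristic $p$ are called $n$-close if $\calO_K/\frakm_K^n\cong\calO_{K'}/\frakm_{K'}^n$. Deligne \cite{Del84} proved that in this case $G_K/G_K^n\cong G_{K'}/G_{K'}^n$, where the ramification groups are in the upper numbering. Together with Kazhdan's counterpart for Hecke algebras \cite{Kaz86}, this is a standard way of moving the local Langlands correspondence between mixed and equal characteristic, see e.g. \cite{LH24}.

In the categorical form of the correspondence, the Galois side is a moduli stack. For $l$-adic coefficients with $l\neq p$, the stacks of \cite{DHKM20}, \cite{Zhu20}, \cite{FS21} are built from the Weil group, so Deligne's theorem applies to them as it stands. For $p$-adic coefficients, the relevant object is the Emerton--Gee stack $\calX_K$ of \'etale $(\varphi,\Gamma)$-modules \cite{EG23}. If $K$ has characteristic $p$, we use the same notation for the stack of \'etale $\varphi$-modules \cite{PR09}, \cite{EG21}. Points of $\calX_K$ with values in a finite ring are Galois representations, but general points are not. For example, a family of reducible representations can specialise to an irreducible one. This raises the question whether Deligne's isomorphism respects the algebraic structure of these stacks.

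The question cannot be answered by comparing deformation rings. Indeed, Wang-Erickson's stack of Galois representations \cite{WE18} has the same points as $\calX_K$ in every finite ring, and yet is a different stack. Our first main result gives a positive answer for all $n$ and in all characteristics. We say that a representation of $G_K$ has depth $\leq r$ if it is trivial on $G_K^t$ for all $t>r$.

\begin{thm}[Theorem \ref{main1}]\label{intro1}
For every real number $r\geq0$, the representations of depth $\leq r$ are the points, with values in finite rings, of a closed substack $\calX_K^{\leq r}$ of $\calX_K$. If $K$ and $K'$ are $n$-close and $r<n$, there is an isomorphism of stacks over ${\rm Spf}(\bZ_p)$
\[
\calX_K^{\leq r}\simeq\calX_{K'}^{\leq r}
\]
which is given by Deligne's isomorphism on points with values in finite rings.
\end{thm}

\begin{cor}[Corollary \ref{union}]
Let $E=k((u))$ with $k$ finite. Then $\calX_E$ is the increasing union of the $\calX_E^{\leq r}$, and $\calX_E^{\leq r}$ is a closed substack of $\calX_K$ for every finite extension $K/\bQ_p$ with residue field $k$ and ramification index $e_K>r$.
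\end{cor}

The proof goes as follows. A point of $\calX_K$ with values in a ring $A$ is a $\varphi$-module over a completed tensor product of $A$ with $W(C^\flat)$, together with an action of $G_K$. Here $C^\flat$ is the tilt of a completed algebraic closure of $K$. We identify the tilts attached to $K$ and $K'$ in such a way that corresponding elements of $G_K$ and $G_{K'}$ differ by an automorphism close to the identity. We then keep the $\varphi$-module, and correct the Galois action by a Taylor series. The Frobenius structure produces this series formally over any $A$. The essential point is that its convergence can be tested on finite quotients of $A$.

\begin{prop}[Proposition \ref{convergence}]\label{intro-conv}
The Taylor series of a family of \'etale $\varphi$-modules converges on the disc $v(X)>r$ if and only if all its specialisations to finite rings have depth $\leq r$. It suffices to check this on a schematically dense set of specialisations.
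\end{prop}

Tilting only sees $\calO_K/p$. To treat $r\geq e_K$, we first pass to a finite extension of depth $\leq r$ over which the depth bound becomes smaller than the absolute ramification index.

\begin{rmk}
Several ingredients have earlier forms. The description of ramification by discs goes back to \cite{Del84}, \cite{Fon85}, \cite{AS02}, and the use of Frobenius to control Taylor series goes back to Dwork. Hattori \cite{Hat14} used tilting to compare Galois groups of close fields whose truncations are killed by $p$. Breuil \cite{Bre99} used ramification bounds to study restriction to the Kummer tower. For Breuil--Kisin modules of bounded height, the Galois action extends canonically to an open subgroup of $G_K$, by \cite{CL11} and, in families, by \cite[Chapter 4]{EG23}. In height one it extends to $G_K$, see \cite{Kis09}. Proposition \ref{intro-conv} replaces the height of a lattice by the exact ramification bound, which is what Theorem \ref{intro1} requires.
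\end{rmk}

Next we turn to the geometry of $\calX_K$ for a $p$-adic field $K$. The irreducible components $\calX^{\underline k}$ of its reduced substack are labelled by Serre weights $\underline k$. Finding the representations which lie on a given component is the geometric counterpart of the Serre weight problem of \cite{GHS18}. As is pointed out in \cite[Section 1.4]{EG23}, the difficulty is to understand how reducible families degenerate. The answer is known in rank two \cite{CEGS22}. In general rank there are results under genericity assumptions \cite{LLHLM20}, \cite{LLHLM22}, which require $p$ to be large compared with $e_K$ and the rank. See also \cite{BGK26} and \cite{BLL26} for recent work on reductions of crystalline representations and on Serre weights in rank three.

Proposition \ref{intro-conv} allows us to write down degenerations in characteristic $p$ and to import them into $\calX_K$. We call $\underline k=(k_{\sigma,i})$ regular if for each $i$ there is an embedding $\sigma$ of the residue field with $k_{\sigma,i}-k_{\sigma,i+1}<p-1$.

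\begin{thm}[Theorem \ref{main2}]\label{intro2}
Suppose $e_K\geq p$, and let $\underline k$ be a regular Serre weight. A tamely ramified representation $\bar\rho:G_K\to\GL_d(\bar\bF_p)$ lies on $\calX^{\underline k}$ if and only if $\det\bar\rho|_{I_K}$ is the character prescribed by $\underline k$.
\end{thm}

\begin{rmk}
There is no restriction on $p$, on $d$ or on the residue field, and all semisimple $\bar\rho$ are covered. Some condition on $\underline k$ is necessary, since in rank two a Steinberg component has no irreducible points. We do not treat the irregular components or the case $e_K<p$. Theorem \ref{intro2} is purely local and makes no assertion about modularity.
\end{rmk}

\subsection*{Convention}
\begin{enumerate}
\item A local field $L$ is non-archimedean with finite residue field $k_L$ of characteristic $p$. We write $e_L$ for the normalised valuation of $p$, so $e_L=\infty$ in characteristic $p$.
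\item We write $G_L^{r+}$ for the closure of $\bigcup_{t>r}G_L^t$, and $\psi_{F/L}$ for the Herbrand function. A Galois extension $F/L$ has depth $\leq r$ if $G_L^{r+}$ fixes it. If $F/L$ is also finite, then $G_F^{\psi_{F/L}(r)+}=G_L^{r+}$.
\item A coefficient ring is a finite type $\bZ/p^a$-algebra $A$, for some $a\geq1$. An ideal $I$ is cofinite if $A/I$ is finite. A set of cofinite ideals is separating if its intersection is zero. The set of all cofinite ideals is separating by Krull's theorem.
\item For a series $h$ over a finite field, $[h]$ denotes its coefficientwise Teichm\"uller lift. The rank $d$ is omitted from the notation for stacks.
\end{enumerate}

\section{\texorpdfstring{$\calX_K^{\leq r}\simeq\calX_{K'}^{\leq r}$}{Comparison of close fields}}

\subsection{The stack \texorpdfstring{$\calX_K^{\leq r}$}{of bounded depth}}

Let $K$ be a local field, $C$ a completed algebraic closure and $C^\flat$ its tilt. The multiplicative map $x\mapsto x^\sharp$ from $C^\flat$ onto $C$ preserves valuations and identifies $\calO_C/p$ with a quotient ring of $\calO_{C^\flat}$. In characteristic $p$ we have $C^\flat=C$ and $x^\sharp=x$.

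Let $L/K$ be a finite separable extension with uniformiser $\pi_L$. Choose $u\in C^\flat$ with $u^\sharp=\pi_L$ and put $E=k_L((u))$. By \cite{Win83}, $C^\flat$ is a completed algebraic closure of $E$, and $G_E$ is the stabiliser of $u$ in $G_L$. Whenever such a base field $L$ is in use, we normalise valuations by $v(\pi_L)=v(u)=1$. Since $(gu/u)^\sharp=1$, we have
\begin{equation}\label{kummer}
v(gu/u-1)\geq pe_L/(p-1)\qquad\text{for all }g\in G_L.
\end{equation}

For a coefficient ring $A$ killed by $p^a$, put
\[
W(C^\flat)_A=(W_a(\calO_{C^\flat})\otimes A)^\wedge_{[u]}[1/[u]],\qquad \bfA_{E,A}=(W(k_L)\otimes_{\bZ_p}A)((u)).
\]
We embed the second ring in the first by $u\mapsto[u]$. The Frobenius $\varphi$ is $A$-linear and $\varphi(u)=u^p$. An \'etale $\varphi$-module is a finite projective module $M$ with an isomorphism $\varphi^*M\cong M$.

\begin{dfn}
Let $\calC_K(A)$ be the category of \'etale $\varphi$-modules over $W(C^\flat)_A$ with a continuous semilinear action of $G_K$ commuting with $\varphi$. Let $\calX_K(A)$ be the groupoid of its objects of rank $d$.
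\end{dfn}

\begin{thm}[{\cite[Proposition 2.7.8]{EG23}}]\label{descent}
Extension of scalars identifies \'etale $\varphi$-modules over $\bfA_{E,A}$ with $\calC_E(A)$. If $K$ is $p$-adic, it identifies projective \'etale $(\varphi,\Gamma)$-modules with coefficients in $A$ with $\calC_K(A)$.
\end{thm}

So $\calX_K$ is the stack of the introduction. It is limit preserving by \cite[Corollary 3.1.5, Lemma 3.2.19]{EG23}, and hence it is enough to work with coefficient rings.

For $N\in\calC_K(A)$ and a cofinite ideal $I$, the base change $N_I$ to $A/I$ is $V_I\otimes_{\bZ_p}W(C^\flat)$, where $V_I=N_I^{\varphi=1}$ is a representation of $G_K$ on a finite projective $A/I$-module.

\begin{dfn}[Depth]
We say that $N$ has depth $\leq r$ if every $V_I$ has depth $\leq r$. This condition is stable under base change and defines $\calC_K^{\leq r}(A)$ and $\calX_K^{\leq r}(A)$.
\end{dfn}

\begin{lem}\label{inject}
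If $I$ runs through a separating set of ideals, then $N\to\prod_IN_I$ is injective.
\end{lem}
\begin{proof}
We may take $N=W(C^\flat)_A$. The $\bZ/p^a$-module $W_a(\calO_{C^\flat})/[u]$ is flat, hence free. Lifting a basis, we get a free module $\Lambda$ with $W(C^\flat)_A=(\Lambda\otimes A)(([u]))$, functorially in $A$. The claim follows coefficient by coefficient.
\end{proof}

We now recall Deligne's theorem in the form we need. The truncation $\Tr_n(F)$ of a local field consists of the ring $\calO_F/\frakm_F^n$, the valued group $F^\times/(1+\frakm_F^n)$, and the natural map from the integral elements of the latter to the former. Any isomorphism of the rings extends to one of truncations, by choosing matching uniformisers.

\begin{thm}[{\cite[Th\'eor\`eme 2.8 and Section 3]{Del84}}]\label{Deligne}
An isomorphism $\Tr_n(K)\cong\Tr_n(K')$ gives an isomorphism $D:G_K/G_K^n\to G_{K'}/G_{K'}^n$ preserving the ramification filtrations. For finite Galois extensions $F/K$ and $F'/K'$ corresponding under $D$, there are isomorphisms $\alpha_F:\Tr_{ne_{F/K}}(F)\to\Tr_{ne_{F/K}}(F')$ such that
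\begin{equation}\label{Deligne-cong}
\alpha_{F_2}(gx)\equiv D(g)\alpha_{F_1}(x)\pmod{1+\frakm_{F_1'}^{\psi_{F_1/K}(n)}\calO_{F_2'}}
\end{equation}
for all $F_1\subset F_2$, $g\in G_K$ and $x\in F_1^\times$.
\end{thm}

The congruence \eqref{Deligne-cong} is Deligne's equivalence relation on morphisms of truncations. Here is the main result of this section.

\begin{thm}\label{main1}
Let $r\geq0$.
\begin{enumerate}
\item $\calX_K^{\leq r}$ is a closed substack of $\calX_K$.
\item In the situation of Theorem \ref{Deligne}, suppose $r<n$. There is a rank preserving exact tensor equivalence $\calC_K^{\leq r}(A)\simeq\calC_{K'}^{\leq r}(A)$, compatible with base change in $A$, which is transport of structure along $D$ when $A$ is finite. In particular, $\calX_K^{\leq r}\simeq\calX_{K'}^{\leq r}$.
\end{enumerate}
\end{thm}

The proof has two parts. The first takes place in characteristic $p$, and lets automorphisms of $C^\flat$ close to the identity act on families of bounded depth. The second shows that $G_K$ and $G_{K'}$ differ by such automorphisms.

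\subsection{Taylor series}

\subsubsection{Ramification and discs}

Let $F/L$ be a finite Galois extension of local fields, with inertia group $J$ of order $e'$ and uniformiser $\pi_F$. Write $\pi_L=[h](\pi_F)$ with $h\in T^{e'}k_F[[T]]^\times$. By Weierstrass preparation, $[h](T)-\pi_L$ is a unit times $\prod_{\sigma\in J}(T-\sigma\pi_F)$. Hence
\begin{equation}\label{P}
P(Y):=\frac{[h](\pi_F(1+Y))}{\pi_L}-1=\sum_{j\geq1}c_jY^j
\end{equation}
is a unit of $\calO_F[[Y]]$ times $\prod_{\sigma\in J}(Y-(\sigma\pi_F/\pi_F-1))$. By \cite[Chapter IV, Section 3]{Ser79}, for $\delta\geq0$ we get
\begin{equation}\label{herbrand}
\min_j\big(v(c_j)+j\delta\big)=\sum_{\sigma\in J}\min\big(\delta,v(\sigma\pi_F/\pi_F-1)\big)=\psi_{F/L}^{-1}(e'\delta).
\end{equation}

Fix $r\geq 0$ and put $\delta_F=\psi_{F/L}(r)/e'\leq r$. For nonzero $x,y$ in $C$ or in $C^\flat$, we write
\[
x\sim_Fy\quad\Longleftrightarrow\quad v(x/y-1)>\delta_F.
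\]
An element $\sigma\in J$ lies in the image of $G_L^{r+}$ exactly when $\sigma\pi_F\sim_F\pi_F$. So if $F/L$ has depth $\leq r$, the $\sigma\pi_F$ for $\sigma\in J$ are pairwise inequivalent, and
\begin{equation}\label{newton}
v(c_1)+\delta_F=r,\qquad v(c_j)+j\delta_F\geq r\quad\text{for all }j.
\end{equation}
In this case $P$ is an isomorphism from the disc $v(Y)>\delta_F$ onto the disc $v(X)>r$. Its inverse $H(X)=\sum_{j\geq1}d_jX^j$ satisfies $v(d_j)+jr\geq\delta_F$.

For the rest of this subsection the base field is $E=k((u))$. For a finite Galois extension $F=k_F((\varpi))$ with $u=h(\varpi)$, let $\bfA_F\subset W_a(C^\flat)$ be the finite \'etale extension of $\bfA_E=W_a(k)((u))$ lifting $F$. We may identify it with $W_a(k_F)((\varpi))$, with $u=[h](\varpi)$. On rings of Laurent series, $v$ denotes the order, normalised by $v(u)=1$.

For such a ring $R$ and $z=\sum z_jX^j\in R[[X]]$, put $w_t(z)=\inf_j(v(z_j)+jt)$ and
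\[
R\{X\}_r=\{z\in R[[X]]:w_t(z)>-\infty\text{ for all }t>r\}.
\]
We can evaluate such a series at any element $\xi$ whose reduction $\bar\xi$ modulo $p$ has valuation $>r$. Indeed, write $\xi=\xi_0+p\xi_1$ with $\xi_0$ a lift of $\bar\xi$ of the same valuation. As $p^a=0$, the binomial theorem shows that $\xi^j$ has valuation at least $jv(\bar\xi)-O(1)$. The same remark applies to substitution of series, using $w_t$ in place of $v$.

Let $\theta:\bfA_E\to\bfA_E[[X]]$ be the map $z(u)\mapsto z(u(1+X))$. By \'etaleness it extends uniquely to a homomorphism $\theta:\bfA_F\to\bfA_F[[X]]$ which is the identity modulo $X$. We set $\varphi(X)=(1+X)^p-1$. Then $\theta$ commutes with $\varphi$, again by \'etaleness.

\begin{dfn}
Let $F/E$ have depth $\leq r$. An isometric automorphism $\gamma$ of $C^\flat$ is small on $F$ if $\gamma x\sim_Fx$ for all $x\in F^\times$. Equivalently, $\gamma$ fixes $k_F$ and $\gamma\varpi\sim_F\varpi$.
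\end{dfn}

For such $\gamma$, the element $\gamma u/u-1=P(\gamma\varpi/\varpi-1)$ has valuation $>r$. For any isometric $\gamma$ we put $\xi_\gamma=[\gamma u/u]-1$.

\begin{lem}\label{elements}
Let $F/E$ be a finite Galois extension and $x\in\bfA_F$.
\begin{enumerate}
\item If $F/E$ has depth $\leq r$, then $\theta(x)\in\bfA_F\{X\}_r$, and $\gamma x=\theta(x)(\xi_\gamma)$ for every $\gamma$ which is small on $F$.
\item If $\theta(x)\in\bfA_F\{X\}_r$, then $x$ is fixed by $G_E^{r+}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Modulo $p$, the map $\theta$ sends $z(\varpi)$ to $z(\varpi(1+H(X)))$, which lies in $F\{X\}_r$. The surjection $\bfA_F\{X\}_r\to F\{X\}_r$ has nilpotent kernel. So this map lifts to a map $\bfA_F\to\bfA_F\{X\}_r$ extending $\theta|_{\bfA_E}$, and the lift is $\theta$ by uniqueness.

The maps $\gamma$ and $x\mapsto\theta(x)(\xi_\gamma)$ agree on $\bfA_E$. They agree modulo $p$, because $\gamma\varpi/\varpi-1=H(\gamma u/u-1)$. Hence they agree by \'etaleness.

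(2) Let $\tau:\bfA_F\to\bfA_F[[Y]]$ send $z(\varpi)$ to $z(\varpi(1+Y))$, and put $\tilde P=\tau(u)/u-1$, a lift of $P$. By \'etaleness, we have the formal identity $\tau(x)=\theta(x)(\tilde P(Y))$.

Let $\sigma\in G_E^{r+}$ and $\eta=\sigma\varpi/\varpi-1\in\bfA_F$. Choose $\delta$ with $\delta_F<\delta<v(\bar\eta)$. By \eqref{herbrand}, we have $w_\delta(P)>r$. So the substitution $\theta(x)(\tilde P)$ converges for $w_\delta$, and we may evaluate the identity at $Y=\eta$. Since $\tilde P(\eta)=\sigma u/u-1=0$, we obtain $\sigma x=\tau(x)(\eta)=\theta(x)(0)=x$.
\end{proof}

\subsubsection{Families of \'etale \texorpdfstring{$\varphi$}{phi}-modules}

The same formulas define $\theta$ on $\bfA_{E,A}$ and $\varphi$ on $\bfA_{E,A}[[X]]$.

\begin{cons}[Taylor series]\label{taylor}
Let $M$ be an \'etale $\varphi$-module over $\bfA_{E,A}$. There is a unique $\theta$-semilinear map $\theta_M:M\to M[[X]]$ which commutes with $\varphi$ and is the identity modulo $X$.

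To see this, write $M$ as the image of an idempotent matrix $\Pi$. Let $\Phi$ and $\Psi$ be the matrices of $\varphi^*M\to M$ and of its inverse, extended by zero. We need a matrix $Z=\Pi Z\theta(\Pi)$, congruent to $\Pi$ modulo $X$, with
\begin{equation}\label{frob}
Z=\Phi\,\varphi(Z)\,\theta(\Psi),\qquad\text{or equivalently}\qquad\varphi(Z)=\Psi\,Z\,\theta(\Phi).
\end{equation}
Put $Z^{(0)}=\Pi\theta(\Pi)$ and $Z^{(m+1)}=\Phi\varphi(Z^{(m)})\theta(\Psi)$. Since $\varphi^m(X)\in X(p,X)^m$ tends to zero $X$-adically, this sequence converges to the unique solution. The construction is functorial and commutes with base change in $A$.
\end{cons}

We call $M$ \emph{$r$-convergent} if $Z$ has entries in $\bfA_{E,A}\{X\}_r$. Suppose this holds. Let $\gamma$ be an isometric automorphism of $C^\flat$ fixing $k$, with $v(\gamma u/u-1)>r$. We then have a $\gamma$-semilinear operator on $M\otimes W(C^\flat)_A$ given by
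\begin{equation}\label{T}
T_\gamma(m\otimes x)=\theta_M(m)(\xi_\gamma)\cdot\gamma(x).
\end{equation}
It commutes with base change in $A$. For each $t>r$, the series converges uniformly on the set of $\gamma$ with $v(\gamma u/u-1)\geq t$.

\begin{lem}\label{finite}
Suppose $A$ is finite, and let $V$ be the representation of $G_E$ attached to $M$. Then $M$ is $r$-convergent if and only if $V$ has depth $\leq r$. If $V$ is split by a finite Galois extension $F/E$ of depth $\leq r$ and $\gamma$ is small on $F$, then $T_\gamma=\id\otimes\gamma$ on $V\otimes W(C^\flat)$.
\end{lem}
\begin{proof}
Let $F$ split $V$. Then $M=(V\otimes\bfA_F)^{G_E}$, and $M$ generates $V\otimes\bfA_F$. The uniqueness argument of Construction \ref{taylor} works over $\bfA_F$, so $\theta_M$ is the restriction of $\id\otimes\theta$. Write $V$ as a sum of cyclic groups and apply Lemma \ref{elements} to the coordinates of elements of $M$. Part (1) gives the convergence and the formula for $T_\gamma$.

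Conversely, if $M$ is $r$-convergent, then part (2) shows that $\id\otimes\sigma$ fixes $M$ for $\sigma\in G_E^{r+}$. So does $\sigma\otimes\sigma$. Hence $\sigma\otimes\id$ fixes $M$, and $\sigma$ is trivial on $V$.
\end{proof}

\begin{prop}\label{convergence}
Let $A$ be a coefficient ring and $M$ an \'etale $\varphi$-module over $\bfA_{E,A}$. The following are equivalent:
\begin{enumerate}
\item $M$ is $r$-convergent;
\item $M$ has depth $\leq r$;
\item $V_I$ has depth $\leq r$ for all $I$ in some separating set of ideals.
\end{enumerate}
Moreover, these conditions hold for all sufficiently large $r$.
\end{prop}
\begin{proof}
By Lemma \ref{finite}, (1) implies (2), and (2) clearly implies (3). To prove that (3) implies (1), fix $t>r$. We claim that over any coefficient ring killed by $p^a$, a series $z$ with $w_t(z)$ finite satisfies
\begin{equation}\label{expansion}
w_t(\varphi(z))\leq p\,w_t(z)+ap(t+1).
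\end{equation}
For a nonzero coefficient $b$, let $\nu(b)<a$ be the largest $l$ such that $p^l$ divides $b$. Put
\[
w^\lambda\Big(\sum b_{ij}u^iX^j\Big)=\inf_{b_{ij}\neq0}\big(i+jt+\lambda\nu(b_{ij})\big),
\]
so that $w_t\leq w^\lambda\leq w_t+a\lambda$. Take $\lambda=t+1$. Let $\varphi_0$ be defined like $\varphi$, but with $X\mapsto X^p$. As $\varphi$ is an automorphism of $W(k)\otimes A$, we have $w^{p\lambda}(\varphi_0(z))=pw^\lambda(z)$. On the other hand, $\varphi(X)^j-X^{pj}$ is a sum of terms in $p^lX^{p(j-l)}\bZ[X]$ with $1\leq l\leq j$. This gives $w^{p\lambda}(\varphi(z)-\varphi_0(z))\geq pw^\lambda(z)+p$. Thus $w^{p\lambda}(\varphi(z))=pw^\lambda(z)$, which proves the claim.

Choose $c\geq0$ with $v(\Phi)+v(\Psi)\geq-c$. Let $Z_I$ be the reduction of $Z$ modulo an ideal $I$ as in (3). By Lemma \ref{finite}, we have $w_t(Z_I)>-\infty$. If $Z_I\neq0$, then \eqref{frob} and \eqref{expansion} give
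\[
w_t(Z_I)-c\leq w_t(\varphi(Z_I))\leq p\,w_t(Z_I)+ap(t+1).
\]
So $w_t(Z_I)\geq-(c+ap(t+1))/(p-1)$. This bound is independent of $I$, and it asserts the vanishing of certain coefficients. Hence it holds for $Z$, and (1) follows.

For the last statement, note that $\Delta=Z^{(1)}-Z^{(0)}$ has no constant term in $X$ and has bounded coefficients. So $w_t(\Delta)\to\infty$ as $t\to\infty$. Modulo $p^a$, the polynomial $(1+X)^{p^m}-1$ has no terms of degree less than $p^{m-a}$. It follows that
\[
w_t(Z^{(m+1)}-Z^{(m)})\geq p^m\big(w_{t/p^a}(\Delta)-c\big).
\]
For large $t$ the right hand side is nonnegative for all $m$, so $w_t(Z)>-\infty$.
\end{proof}

\subsection{Tilting extensions of small depth}

We return to a local field $L$ of any characteristic, with $E=k_L((u))\subset C^\flat$. Assume $r<e_L$. Then $\sharp$ identifies $\calO_{C^\flat}$ and $\calO_C$ modulo the elements of valuation $>r$. In particular, $x\sim_Fy$ in $C^\flat$ if and only if $x^\sharp\sim_Fy^\sharp$. The next lemma is a form of Krasner's lemma, in the spirit of \cite{Del84} and \cite{Hat14}.

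\begin{lem}\label{tilt}
Let $F/L$ be a finite Galois extension of depth $\leq r<e_L$, with ramification index $e'$ and uniformiser $\pi_F$. Let $h\in T^{e'}k_F[[T]]^\times$ satisfy $[h](\pi_F)\sim_L\pi_L$.
\begin{enumerate}
\item If $x\in C^\flat$ and $x^\sharp\sim_F\pi_F$, then $h(x)^\sharp\sim_L\pi_L$.
\item There is a unique $\varpi\in C^\flat$ with $h(\varpi)=u$ and $\varpi^\sharp\sim_F\pi_F$.
\item The field $F^\flat=k_F((\varpi))$ is the separable extension of $E$ with group $G_E\cap G_F$. The map $\Gal(F^\flat/E)\to\Gal(F/L)$ is an isomorphism preserving the ramification filtrations.
\end{enumerate}
Moreover, every finite Galois extension of $E$ of depth $\leq r$ is of the form $F^\flat$.
\end{lem}
\begin{proof}
Choose $x_0$ with $x_0^\sharp=\pi_F$, and put
\[
P^\flat(Y)=h(x_0(1+Y))/u-1=\sum_{j\geq0}c_j^\flat Y^j.
\]
By assumption, $h$ agrees with the Teichm\"uller expansion of $\pi_L$ in all degrees $\leq e'(1+r)$. Also $(x_0^i/u)^\sharp=\pi_F^i/\pi_L$. So $P^\flat$ and the series $P$ of \eqref{P} have the same coefficients modulo elements of valuation $>r$. Hence $v(c_0^\flat)>r$, and the $c_j^\flat$ satisfy \eqref{newton}. On the disc $v(Y)>\delta_F$, the series $P^\flat$ therefore takes values of valuation $>r$ and has exactly one zero. This proves (1) and (2).

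Apply (2) to $\sigma\pi_F$, for $\sigma$ in the inertia group of $F/L$. We get $e'$ pairwise inequivalent zeros $\varpi_\sigma$ of $h(T)-u$. These are all its zeros in the open unit disc, so $F^\flat/E$ is separable of degree $[F:L]$. If $g\in G_E$ fixes $k_F$ and acts on $F$ as $\sigma$, then $g\varpi=\varpi_\sigma$ by uniqueness. Thus an element of $G_E$ fixes $F^\flat$ if and only if it fixes $F$. Comparing degrees, we see that the Galois groups are the same. For $\sigma\neq1$ we have $v(\varpi_\sigma/\varpi-1)=v(\sigma\pi_F/\pi_F-1)$, as the latter is at most $\delta_F$. This proves (3).

By (3), we have a surjection $G_E/G_E^{r+}\to G_L/G_L^{r+}$, and it remains to see that it is injective. This is clear in characteristic $p$. Otherwise $L$ and $E$ are $e_L$-close, so the two groups are isomorphic by Theorem \ref{Deligne}. They have finitely many open subgroups of each index, since $G_L$ does. Hence every open subgroup of the source is the preimage of one of the target, and the kernel is trivial.
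\end{proof}

The condition $r<e_L$ can always be reached after a finite extension.

\begin{lem}\label{enlarge}
For every local field $K$ and every $r\geq0$, there is a finite Galois extension $L/K$ of depth $\leq r$ with $\psi_{L/K}(r)<e_L$.
\end{lem}
\begin{proof}
We may assume that $K$ is $p$-adic. The ratio $\psi_{L/K}(r)/e_L$ does not increase when $L$ is enlarged. Suppose it is at least $1$ for some $L$ of depth $\leq r$. Choose $b\in\{e_L,e_L-1\}$ prime to $p$; then $e_L/2\leq b<pe_L/(p-1)$. By local class field theory, there is a cyclic extension $L_1/L$ of degree $p$ with ramification break $b$.

Since $b\leq\psi_{L/K}(r)$, the group $G_K^{r+}$ fixes $L_1$, and hence also its Galois closure over $K$. We have $\psi_{L_1/L}(x)=px-(p-1)b$ for $x\geq b$. So passing to this Galois closure lowers the ratio by at least $(p-1)b/(pe_L)\geq1/4$. After finitely many steps the ratio is less than $1$.
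\end{proof}

\subsection{Comparison of the two stacks}

Fix $L/K$ as in Lemma \ref{enlarge}, and put $r_L=\psi_{L/K}(r)$. We apply the previous subsections to $L$ and $E=k_L((u))$, with the bound $r_L$. In what follows, $F$ runs through the finite Galois extensions of $K$ of depth $\leq r$ containing $L$. The relation $x\sim_Fy$ says that $x/y-1$ has valuation greater than $\psi_{F/K}(r)$ in the normalisation of $F$. So it is unchanged if we replace the base $L$ by an intermediate field.

Now suppose we are in the situation of Theorem \ref{Deligne}, with $r<n$. The isomorphism $\alpha_L$ gives $\min(e_L,ne_{L/K})=\min(e_{L'},ne_{L/K})$, so $r_L<e_{L'}$ as well. We identify $k_L$ with $k_{L'}$ by $\alpha_L$, and choose a uniformiser $\pi_{L'}$ representing $\alpha_L(\pi_L)$. Then both $C^\flat$ and $C'^\flat$ are completed algebraic closures of $E$. By \eqref{Deligne-cong}, we have
\begin{equation}\label{cong}
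\alpha_{F_2}(gx)\sim_{F_1}D(g)\alpha_{F_1}(x)\qquad\text{for }F_1\subset F_2,\ x\in F_1^\times,\ g\in G_K.
\end{equation}

\begin{prop}\label{common}
There is an isometric $E$-isomorphism $\beta:C^\flat\to C'^\flat$ with the following property. If $g\in G_K$ and $g'\in G_{K'}$ correspond under $D$ modulo $G_K^{r+}$ and $G_{K'}^{r+}$, then $g^{-1}\beta^{-1}g'\beta$ is small on every $F^\flat$.
\end{prop}
\begin{proof}
Call $\beta$ compatible with $F$ if it induces $\alpha_F$ on $k_F$ and
\begin{equation}\label{compatible}
y^\sharp\sim_Fx\quad\Longrightarrow\quad\beta(y)^\sharp\sim_F\alpha_F(x)\qquad\text{for all }x\in F^\times,\ y\in C^\flat.
\end{equation}
By Teichm\"uller expansion, it is enough to check \eqref{compatible} for one uniformiser $x=\pi_F$ and one such $y$. We write $\pi_{F'}$ for a representative of $\alpha_F(\pi_F)$, and $h'$ for the image under $\alpha_F$ of a series $h$ over $k_F$.

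We first show that there is a $\beta$ compatible with a given $F$. Write $\pi_L=[h](\pi_F)$. Then $[h'](\pi_{F'})$ represents $\alpha_F(\pi_L)$, so $[h'](\pi_{F'})\sim_L\pi_{L'}$ by \eqref{cong}. Lemma \ref{tilt} gives $\varpi\in C^\flat$ and $\varpi'\in C'^\flat$ with $h(\varpi)=u=h'(\varpi')$. There is an $E$-isomorphism $k_F((\varpi))\to k_{F'}((\varpi'))$ which is $\alpha_F$ on $k_F$ and sends $\varpi$ to $\varpi'$. Any isometric extension of it is compatible with $F$.

Next we show that if $\beta$ is compatible with $F_2$, then it is compatible with $F_1\subset F_2$. The condition on residue fields follows from \eqref{cong}. Write $\pi_{F_1}=[h](\pi_{F_2})$, and choose $y$ with $y^\sharp=\pi_{F_2}$. By \eqref{cong}, we have $[h'](\pi_{F_2'})\sim_{F_1}\pi_{F_1'}$. Apply Lemma \ref{tilt}(1) to $F_2/F_1$ and to $F_2'/F_1'$. We get
\[
h(y)^\sharp\sim_{F_1}\pi_{F_1},\qquad\beta(h(y))^\sharp=h'(\beta(y))^\sharp\sim_{F_1}\pi_{F_1'},
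\]
as required.

The isometric $E$-isomorphisms form a torsor under the profinite group $G_E$, and compatibility with $F$ is a closed condition. By compactness, some $\beta$ is compatible with all $F$. For $g,g'$ as in the statement, the maps $\beta g$ and $g'\beta$ agree on $k_F$. With $\varpi$ as above, we also have
\[
(\beta g\varpi)^\sharp\sim_F\alpha_F(g\pi_F)\sim_Fg'\pi_{F'}\sim_F(g'\beta\varpi)^\sharp.
\]
This is the desired smallness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For $N\in\calC_K(A)$, let $M$ be the \'etale $\varphi$-module over $\bfA_{E,A}$ attached to $N|_{G_E}$ by Theorem \ref{descent}. Thus $N=M\otimes W(C^\flat)_A$. If $V_I$ has depth $\leq r$, it is split by some $F$. Then $V_I|_{G_E}$ is split by $F^\flat$, which has depth $\leq r_L$ by Lemma \ref{tilt}.

(1) Let $S$ be the set of cofinite ideals $I$ for which $V_I$ has depth $\leq r$, and let $I_0$ be their intersection. Suppose $A\to B$ is a map of coefficient rings such that $N_B$ has depth $\leq r$. The kernel of the map from $A$ to any finite quotient of $B$ belongs to $S$, so $I_0$ maps to zero in $B$. It remains to show that $N_{A/I_0}$ has depth $\leq r$, for then $\Spec(A/I_0)$ represents the locus in question.

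So we may assume that $S$ is separating. Then $M$ is $r_L$-convergent and has depth $\leq r_L$ by Proposition \ref{convergence}. Let $\gamma\in G_K^{r+}$. It fixes every finite Galois extension of $L$ of depth $\leq r_L$. By Lemma \ref{tilt}, it is therefore small on every finite Galois extension of $E$ of depth $\leq r_L$. By Lemma \ref{finite}, $T_\gamma$ acts on $N_I$ as $\id\otimes\gamma$ for every cofinite $I$. For $I\in S$, this is the given action of $\gamma$. By Lemma \ref{inject}, $\gamma$ acts on $N$ as $T_\gamma$. Hence it is trivial on every $V_I$.

(2) We identify $C^\flat$ with $C'^\flat$ by Proposition \ref{common}. Let $N$ have depth $\leq r$, so that $M$ is $r_L$-convergent. For $g'\in G_{K'}$, choose a corresponding $g\in G_K$, and let $g'$ act on $N$ by
\[
g\circ T_{g^{-1}g'}.
\]
By Proposition \ref{common} and Lemma \ref{finite}, this operator acts on $N_I=V_I\otimes W(C^\flat)$ as $D^{-1}(g')\otimes g'$. By Lemma \ref{inject}, it is independent of $g$, commutes with $\varphi$, and defines a semilinear action of $G_{K'}$.

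To check continuity, it is enough to consider the open subgroup $G_{L'}$. For $g'\in G_{L'}$ we can choose $g$ in $G_E$, since $G_E$ surjects onto $G_L/G_L^{r_L+}$. Then $g$ fixes $M$ and $u$, so $g'$ sends $m\in M$ to $\theta_M(m)(\xi_{g'})$. By \eqref{kummer}, this series converges uniformly in $g'$. As $M$ is finitely generated and generates $N$, the action is continuous.

We have thus made the $\varphi$-module $N$ into an object of $\calC_{K'}^{\leq r}(A)$, whose finite specialisations are the transports of the $V_I$ along $D$. By Lemma \ref{inject}, this construction is compatible with morphisms, tensor products and base change, and the same construction from $K'$ to $K$ is its inverse. It is exact and preserves ranks because the underlying modules do not change.
\end{proof}

\begin{cor}\label{union}
Let $E=k((u))$. Then $\calX_E=\varinjlim_r\calX_E^{\leq r}$. For every $p$-adic field $K$ with residue field $k$ and $e_K>r$, the stack $\calX_E^{\leq r}$ is isomorphic to a closed substack of $\calX_K$. In particular, it is a Noetherian formal algebraic stack.
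\end{cor}
\begin{proof}
The first assertion is the last statement of Proposition \ref{convergence}. The fields $K$ and $E$ are $e_K$-close, so the rest follows from Theorem \ref{main1} and \cite[Theorem 1.2.1]{EG23}.
\end{proof}

\section{Tame points of \texorpdfstring{$\calX^{\underline k}$}{the irreducible components}}

In this section, $K$ is a finite extension of $\bQ_p$ with residue field $k$ of degree $f$, and $E=k((u))$ is attached to a uniformiser of $K$. We write $\bF=\bar\bF_p$, and $\ur(a)$ for the unramified character sending Frobenius to $a$. Each family of $\varphi$-modules below is defined over a finite subfield of $\bF$, which we enlarge without comment. We will use the following description of the components.

\begin{thm}[{\cite[Theorems 5.5.12 and 6.5.1]{EG23}}]\label{EG-components}
The irreducible components $\calX^{\underline k}$ of the reduced substack of $\calX_K$ over $\bF$ are indexed by Serre weights. For each $\underline k$, there are characters $\chi_1,\dots,\chi_d$ of $G_K$ such that the points of a dense open substack of $\calX^{\underline k}$ have a filtration with graded pieces $\chi_1\ur(a_1),\dots,\chi_d\ur(a_d)$, the first being the subobject. If $\underline k$ is regular, the eigenvalue morphism $(a_1,\dots,a_d)$ to $\bG_m^d$ is dominant.
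\end{thm}

\begin{thm}\label{main2}
Suppose $e_K\geq p$ and $\underline k$ is regular. A tamely ramified representation $\bar\rho:G_K\to\GL_d(\bF)$ lies on $\calX^{\underline k}$ if and only if $\det\bar\rho$ and $\chi_1\cdots\chi_d$ agree on $I_K$.
\end{thm}

We will deform $\bar\rho$ until it acquires an unramified twist of $\chi_1$ as a subrepresentation, with tame quotient, and then use induction. The deformation is built over $E$ and has depth $\leq p+1$. The hypothesis $e_K\geq p$ is used only through the inequality $p+1<pe_K/(p-1)$.

\subsection{Families in \texorpdfstring{$\calX_K$}{the Emerton--Gee stack}}

\begin{prop}\label{import}
Let $r<pe_K/(p-1)$. There is an exact functor $\calC_E^{\leq r}(A)\to\calC_K(A)$, compatible with base change, which is a right inverse of restriction. For finite $A$, it sends a tame representation of $G_E$ to its unique tame extension to $G_K$.
\end{prop}
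\begin{proof}
Let $M$ have depth $\leq r$. By Proposition \ref{convergence} and \eqref{kummer}, the operators $T_g$ of \eqref{T} are defined for all $g\in G_K$ and depend continuously on $g$. We need to see that they form an action commuting with $\varphi$.

Let $F=k_F((\varpi))$ be a finite Galois extension of $E$ of depth $\leq r$, with $u=h(\varpi)$. We claim that there is a unique $\vartheta(g)\in\Gal(F/E)$ with $gx\sim_F\vartheta(g)x$ for all $x\in F^\times$. Uniqueness holds because no nontrivial element of $\Gal(F/E)$ is small on $F$. For existence, multiply $g$ by an element of $G_E$ so that it fixes $k_F$. Then $g\varpi$ is a zero of $h(T)-gu$. By \eqref{newton} and \eqref{kummer}, each of the disjoint discs $T\sim_F\sigma\varpi$, for $\sigma$ in the inertia group, contains one zero. These are all the zeros in the open unit disc, and the claim follows.

The map $\vartheta$ is a homomorphism by uniqueness. If $\sigma\in G_E$ lifts $\vartheta(g)$, then $g\sigma^{-1}$ is small on $F$ and $T_g=T_{g\sigma^{-1}}\circ\sigma$. So if $F$ splits $V_I$, then $T_g$ acts on $V_I\otimes W(C^\flat)$ as $\vartheta(g)\otimes g$, by Lemma \ref{finite}. Now Lemma \ref{inject} gives the desired action.

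Finally, $\vartheta$ maps $I_K$ into the inertia group of $F/E$. If $F/E$ is tame, it therefore kills wild inertia. The tame extension is unique because $G_E$ surjects onto the tame quotient of $G_K$.
\end{proof}

For characters $\chi=(\chi_1,\dots,\chi_d)$, let $U(\chi)$ be the set of representations having a filtration with graded pieces $\chi_i'=\chi_i\ur(a_i)$, in this order, such that $\chi_i'/\chi_j'$ is not the mod $p$ cyclotomic character for $i<j$. Let $\calZ(\chi)$ be its closure in the reduced substack of $\calX_K$ over $\bF$. The next lemma uses the families of extensions of \cite[Chapter 5]{EG23}.

\begin{lem}\label{extensions}
\begin{enumerate}
\item $\calZ(\chi)$ is irreducible. If $\underline k$ is regular and $\chi$ is as in Theorem \ref{EG-components}, then $\calX^{\underline k}=\calZ(\chi)$.
\item Let $\bar\rho'\in\calZ(\chi_2,\dots,\chi_d)$, and suppose $\Ext^2_{G_K}(\bar\rho',\chi_1\ur(a))=0$. Then every extension of $\bar\rho'$ by $\chi_1\ur(a)$ lies in $\calZ(\chi)$.
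\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Lemma 5.1.2, Theorem 5.1.22]{EG23}, the Herr complex of a family over an affine $\bF$-variety is perfect in degrees $[0,2]$, commutes with base change, and computes extensions in degree one. So on an affine open subset where $H^2$ vanishes, $H^1$ is a finite module whose formation commutes with base change.

(1) We show by induction that $U(\chi)$ is the set of fibres of a family over an irreducible affine variety, on which the $a_i$ are invertible functions. Let $S'$ be such a variety for $(\chi_2,\dots,\chi_d)$. The conditions on $\chi_1'/\chi_j'$ define an affine open subset $S$ of $S'\times\bG_m$, on which the relevant $H^2$ vanishes. Choose $m$ generators of $H^1$. Their universal linear combination gives the required family over $S\times\mathbb A^m$.

Hence $\calZ(\chi)$ is irreducible, and $U(\chi)$ contains the points of a dense open subset of it by Chevalley's theorem. If $\underline k$ is regular, then $U(\chi)\cap\calX^{\underline k}$ is dense in $\calX^{\underline k}$ by Theorem \ref{EG-components}. So $\calX^{\underline k}\subset\calZ(\chi)$, and equality holds as $\calX^{\underline k}$ is a component.

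(2) Take a smooth affine chart of $\calZ(\chi_2,\dots,\chi_d)$ around $\bar\rho'$, and let $S'$ be an irreducible component of it through a point over $\bar\rho'$. The points of $S'$ over $U(\chi_2,\dots,\chi_d)$ are dense. On an affine neighbourhood $S$ of $(\bar\rho',a)$ in $S'\times\bG_m$, the module $H^2$ vanishes. So the given extension spreads out to a family over $S$. A dense set of its fibres lies in $U(\chi)$, and hence all of them lie in $\calZ(\chi)$.
\end{proof}

\subsection{Degenerations to tame \texorpdfstring{$\varphi$}{phi}-modules}

An \'etale $\varphi$-module with coefficients in $\bF$ is a sum $M=\bigoplus_{j\in\bZ/f}M_j$ of $\bF((u))$-vector spaces, with $\bF$-linear maps $\varphi:M_{j-1}\to M_j$ which are semilinear for $u\mapsto u^p$. We call this map step $j$. By a basis of $M$, we mean a union of bases of the $M_j$.

\begin{dfn}
\begin{enumerate}
\item A weighted basis of $M$ is a basis $(\bfe_i)$ together with numbers $y_i\in\frac1q\bZ$, for some $q$ prime to $p$, such that the matrix of $\varphi$ in the basis $(u^{-y_i}\bfe_i)$ is an invertible matrix over $\bF[[u^{1/q}]]$.
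\item We call $M$ cyclic of rank $n$ if it has a weighted basis with $\bfe_i\in M_{i\bmod f}$, for $i\in\bZ/nf$, such that $y_i\in(0,1]$ and
\[
\varphi(\bfe_{i-1})=c_iu^{m_i}\bfe_i,\qquad c_i\in\bF^\times,\quad m_i=py_{i-1}-y_i.
\]
Note that the integers $m_i$ are nonnegative.
\end{enumerate}
\end{dfn}

Suppose $M$ has a weighted basis. By Lang's theorem, over a finite unramified extension of $k((u^{1/q}))$, the lattice spanned by the $u^{-y_i}\bfe_i$ has a basis of $\varphi$-invariant vectors. So $M$ is tame.

\begin{lem}\label{cyclic}
Every tame $M$ is a fibre of a family of tame \'etale $\varphi$-modules over an irreducible affine variety, in which direct sums of cyclic modules are dense.
\end{lem}
\begin{proof}
Let the representation $V$ of $M$ be split by a Galois extension $k'((u^{1/q}))$ with $p\nmid q$. For $y\in\frac1q\bZ$, put $M^y=(V\otimes_{\bF_p}k'u^y)^{G_E}$. Then
\[
M=\bigoplus_{y\in(0,1]}M^y\otimes_kE,\qquad uM^y=M^{y+1},\qquad\varphi(M^y)=M^{py}.
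\]
Let $\langle py\rangle\in(0,1]$ be congruent to $py$ modulo $\bZ$. The Frobenius of $M$ is given by linear isomorphisms $M_{j-1}^y\to M_j^{\langle py\rangle}$, multiplied by $u^{py-\langle py\rangle}$. Letting these isomorphisms vary, we get a family over a product of general linear groups. All its fibres have weighted bases. On a dense subset, the composite around each cycle of the permutation $(j-1,y)\mapsto(j,\langle py\rangle)$ is diagonalisable. Such a fibre is a direct sum of cyclic modules.
\end{proof}

\begin{dfn}\label{shallow}
An extension $0\to L\to M\to Q\to0$ of \'etale $\varphi$-modules is shallow if:
\begin{enumerate}
\item $L$ has rank one, with a basis $(\ell_j)$ such that $\varphi(\ell_{j-1})=\lambda_j\ell_j$ and $\lambda_j\in\bF^\times$;
\item there are a weighted basis $(\bfe_i,y_i)$ of $Q$ and a linear section $\iota:Q\to M$ such that, for $\bfe_i\in Q_{j-1}$,
\[
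\varphi(\iota\bfe_i)-\iota\varphi(\bfe_i)=h_i\ell_j\qquad\text{with}\qquad v(h_i)-py_i\geq-(p+1).
\]
\end{enumerate}
\end{dfn}

\begin{lem}\label{depth}
The middle term of a shallow extension has depth $\leq p+1$.
\end{lem}
\begin{proof}
Let $E'/E$ be a finite tame extension over which the lattices of $L$ and $Q$ given by these bases are spanned by invariant vectors. For an invariant vector $x\in Q\otimes E'$, the coordinates of $\varphi(\iota x)-\iota x$ in an invariant $E'$-basis of $L\otimes E'$ have valuation at least $-(p+1)$. So $M$ is split by adjoining to $E'$ the roots of equations $z^p-z=h$ with $v(h)\geq-(p+1)$. Such an extension has depth $\leq(p+1)e_{E'/E}$ over $E'$. Since $E'/E$ is tame, the lemma follows.
\end{proof}

The next proposition contains the main computation.

\begin{prop}\label{degeneration}
Let $N$ be either (A) a cyclic module of rank $n\geq2$, or (B) a direct sum of two cyclic modules of rank one. There is an \'etale $\varphi$-module $N_s$ with coefficients in $\bF[s]$ and constant determinant, whose fibre at $s=0$ is $N$, and whose fibres at all but finitely many $s\in\bF$ are middle terms of shallow extensions.
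\end{prop}
\begin{proof}
We write $y(\bfe)$ for the weight of a basis vector $\bfe$ of $N$. Let $\eta\in(0,1]$ be the largest weight.

\textbf{Step 1}: the family. In case (A), number the basis $\bfe_1,\dots,\bfe_{nf}$ so that $y_f=\eta$, and put $\bfa_j=\bfe_j$ and $\bfb_j=\bfe_{(n-1)f+j}$ for $1\leq j\leq f$. In case (B), let $(\bfa_j)$ and $(\bfb_j)$ be the bases of the two summands. In both cases put $\bfa_0=\bfa_f$ and $\bfb_0=\bfb_f$.

Step $1$ in case (A) will be called the closing step, and all the other steps will be called ordinary. In an ordinary step $j$, we have $\varphi(\bfa_{j-1})=cu^m\bfa_j$ and $\varphi(\bfb_{j-1})=c'u^{m'}\bfb_j$, where $c,c',m,m'$ depend on $j$. We set
\[
\varphi_s(\bfa_{j-1})=cu^m\bfa_j+s(\bfb_j+s\bfa_j),\qquad\varphi_s(\bfb_{j-1})=c'u^{m'}(\bfb_j+s\bfa_j).
\]
In the closing step, we have $\varphi(\bfa_0)=cu^m\bfe_{f+1}$ and $\varphi(\bfb_0)=c'u^{m'}\bfa_1$. We set
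\[
\varphi_s(\bfa_0)=cu^m\bfe_{f+1}+s\bfa_1,\qquad\varphi_s(\bfb_0)=c'u^{m'}\bfa_1.
\]
On the other basis vectors we set $\varphi_s=\varphi$. The determinant of each step is independent of $s$, so this defines an \'etale $\varphi$-module $N_s$ over $\bF[s]$. In every step we have
\begin{equation}\label{mprime}
m'\geq p\,y(\bfb_{j-1})-\eta.
\end{equation}

\textbf{Step 2}: the line $L$. The $\bF[[u]]$-span of the basis is stable under $\varphi_s$. Divide the ordinary steps by $s^2$ and the closing step by $s$. Modulo $s^{-1}$, each step then sends $\bfa_{j-1}$ to $\bfa_j$ and kills the other basis vectors. Apply Hensel's lemma over $\bF[[s^{-1}]]$. We find that $\varphi_s^f\bmod u$ has an eigenvector in the component $j=0$, with nonzero eigenvalue, whose $j$-th image has nonzero $\bfa_j$-coordinate for all $0\leq j\leq f$.

The existence of such a vector is a constructible condition on $s$, and we have verified it over an extension of $\bF(s)$. So it holds for all but finitely many $s\in\bF$. Fix such an $s$, and let $\lambda$ be the eigenvalue. If $x$ lifts the eigenvector, then $\lambda^{-l}\varphi_s^{lf}(x)$ converges $u$-adically as $l\to\infty$. The limit and its images give vectors $\ell_j$ in the lattice with $\varphi_s(\ell_{j-1})=\lambda_j\ell_j$ and $\lambda_j\in\bF^\times$. The $\bfa_j$-coordinate $\alpha_j$ of $\ell_j$ is a unit of $\bF[[u]]$.

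Let $L$ be their span and let $Q=N_s/L$. The basis vectors other than the $\bfa_j$ give a basis of $Q$ and a section $\iota$.

\textbf{Step 3}: the Frobenius of $Q$. In case (A), let $x_i$ be the $\bfe_i$-coordinate of $\ell_{i\bmod f}$. For $f+1\leq i\leq(n-1)f+1$, the vector $\bfe_i$ occurs only in $\varphi_s(\bfe_{i-1})$, with its original coefficient. So $v(x_i)=pv(x_{i-1})+m_i$. As $v(x_f)=0$ and $y_f=\eta$, we get
\begin{equation}\label{tail}
v(x_i)+y_i=p^{i-f}\eta\qquad\text{for }f+1\leq i\leq(n-1)f+1.
\end{equation}

Put $\bfb_j^+=\bfb_j$ in an ordinary step and $\bfb_1^+=\bfe_{f+1}$ in the closing step. We claim that in $Q$,
\begin{equation}\label{quotient}
\varphi_s(\bfb_{j-1})=\epsilon\,u^{m+m'}\bfb_j^++\epsilon'u^{m'}\sum_ix_i\bfe_i,\qquad\epsilon\in\bF[[u]]^\times,\ \epsilon'\in\bF[[u]].
\end{equation}
Here the sum is over the basis vectors of the $j$-th component other than $\bfa_j$ and $\bfb_j^+$. It is empty in case (B). In case (A) it only involves indices with $f+2\leq i\leq(n-1)f+1$.

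In an ordinary step, let $\beta_j$ be the $\bfb_j$-coordinate of $\ell_j$. The equation $\varphi_s(\ell_{j-1})=\lambda_j\ell_j$ gives $\lambda_j(\alpha_j-s\beta_j)=cu^m\varphi(\alpha_{j-1})$. In $Q$, we have
\[
\alpha_j(\bfb_j+s\bfa_j)=(\alpha_j-s\beta_j)\bfb_j-s\sum_ix_i\bfe_i,
\]
and \eqref{quotient} follows. In the closing step, we have $\lambda_1x_{f+1}=cu^m\varphi(\alpha_f)$, and $\alpha_1\bfa_1=-x_{f+1}\bfe_{f+1}-\sum_ix_i\bfe_i$ in $Q$. This again gives \eqref{quotient}. On the remaining basis vectors of $Q$, the formula for Frobenius is unchanged.

\textbf{Step 4}: weights on $Q$. If we omit the sums in \eqref{quotient}, Frobenius permutes the basis of $Q$ cyclically, up to units and powers of $u$. There are unique weights $y'\in\bZ_{(p)}$ making this a weighted basis for that monomial operator. We claim that
\begin{equation}\label{weights}
0\leq y'(\bfe)-y(\bfe)\leq\eta
\end{equation}
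for every basis vector $\bfe$ of $Q$. In case (B), we have $y'(\bfb_j)=y(\bfa_j)+y(\bfb_j)$, so this is clear.

In case (A), the cycle is $f+1\to f+2\to\cdots\to nf\to f+1$. Put $w_i=y_i'-y_i$, and for an edge $i\to i'$ consider $pw_i-w_{i'}$. By \eqref{quotient}, this number is
\[
\begin{cases}
py_{j-1}-y_j&\text{on the edge }\bfb_{j-1}\to\bfb_j,\ 2\leq j\leq f,\\
py_f-y_1&\text{on the edge }nf\to f+1,\\
0&\text{on the other edges.}
\end{cases}
\]
These values are nonnegative. Define $z_i=y_1$ for $f+1\leq i\leq(n-1)f+1$, and $z_{(n-1)f+j}=y_j$ for $1\leq j\leq f$. Then $pz_i-z_{i'}$ has the same values on the first two kinds of edges, and equals $(p-1)y_1$ on the others.

A function $w$ on a cycle with $pw_i\geq w_{i'}$ on every edge is nonnegative, as one sees at its minimum. Applying this to $w$ and to $z-w$, we get $0\leq w_i\leq z_i\leq\eta$. This proves \eqref{weights}.

\textbf{Step 5}: conclusion. Rescale the basis of $Q$ by the powers $u^{-y'}$. By \eqref{mprime}, \eqref{tail} and \eqref{weights}, a term of the sum in \eqref{quotient} contributes a matrix entry of valuation at least
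\[
m'+v(x_i)+y_i'-p\,y'(\bfb_{j-1})\geq(p^2-p-1)\eta>0.
\]
So the weights $y'$ give a weighted basis of $Q$.

The difference $\varphi_s\iota-\iota\varphi_s$ vanishes on all basis vectors of $Q$ except the $\bfb_{j-1}$. Its value there is $h\ell_j$, where $\alpha_jh$ is the $\bfa_j$-coordinate of $\varphi_s(\bfb_{j-1})$. Thus $v(h)\geq m'$, and
\[
v(h)-p\,y'(\bfb_{j-1})\geq-(p+1)\eta\geq-(p+1)
\]
by \eqref{mprime} and \eqref{weights}. Hence the extension is shallow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The restriction to $I_K$ is locally constant on the stack of rank one, by \cite[Section 7.2]{EG23}. So the restriction of the determinant to $I_K$ is constant in connected families, and the condition is necessary.

For the converse, by Lemma \ref{extensions}(1) it suffices to prove the following for every tuple $\chi$: a tame $\bar\rho$ with $\det\bar\rho|_{I_K}=\chi_1\cdots\chi_d|_{I_K}$ lies in $\calZ(\chi)$. We argue by induction on $d$, the case $d=1$ being clear. After twisting, we may assume $\chi_1=1$.

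We have $p+1<pe_K/(p-1)$. So by Propositions \ref{convergence} and \ref{import}, a family of \'etale $\varphi$-modules over an affine variety gives a family in $\calX_K$ as soon as a dense set of its fibres has depth $\leq p+1$. We apply this three times.

First, let $M$ be the $\varphi$-module of $\bar\rho|_{G_E}$, whose image in $\calX_K$ is $\bar\rho$. Since $\calZ(\chi)$ is closed, the family of Lemma \ref{cyclic} allows us to assume that $M$ is a direct sum of cyclic modules. As $d\geq2$, we can then write $M=N\oplus N'$, with $N$ as in Proposition \ref{degeneration} and $N'$ a sum of cyclic modules.

Second, consider the family $N_s\oplus N'$. For all but finitely many $s$, its fibre is a shallow extension of $Q\oplus N'$ by $L$, and has depth $\leq p+1$ by Lemma \ref{depth}. So we get a morphism from the affine line to $\calX_K$ sending $0$ to $\bar\rho$. It is enough to show that each of these shallow extensions maps into $\calZ(\chi)$.

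Third, fix such an $s$. The quotient $Q\oplus N'$ gives a tame representation $\bar\rho'$ of $G_K$. As $L$ is unramified and the determinant is independent of $s$, we have $\det\bar\rho'|_{I_K}=\chi_2\cdots\chi_d|_{I_K}$. By induction, $\bar\rho'\in\calZ(\chi_2,\dots,\chi_d)$. In the block triangular matrix of the extension, replace $\lambda_1$ by $t\lambda_1$ and keep all other entries. This is a family of shallow extensions over $\bG_m$. Its image in $\calX_K$ is a family of extensions of $\bar\rho'$ by pairwise distinct unramified characters. By Tate duality, the relevant $\Ext^2$ vanishes for all but finitely many $t$, and these fibres lie in $\calZ(\chi)$ by Lemma \ref{extensions}(2). Hence so does the fibre at $t=1$.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{LLHLM22}

\bibitem[AS02]{AS02} A.~Abbes and T.~Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. 124 (2002).

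\bibitem[BGK26]{BGK26} B.~Bhatt, T.~Gee and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

\bibitem[BLL26]{BLL26} R.~Bartlett, B.~V.~Le Hung and B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.

\bibitem[Bre99]{Bre99} C.~Breuil, \emph{Une application du corps des normes}, Compositio Math. 117 (1999).

\bibitem[CEGS22]{CEGS22} A.~Caraiani, M.~Emerton, T.~Gee and D.~Savitt, \emph{The geometric Breuil--M\'ezard conjecture for two-dimensional potentially Barsotti--Tate Galois representations}, arXiv:2207.05235.

\bibitem[CL11]{CL11} X.~Caruso and T.~Liu, \emph{Some bounds for ramification of $p^n$-torsion semi-stable representations}, J. Algebra 325 (2011).

\bibitem[Del84]{Del84} P.~Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

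\bibitem[DHKM20]{DHKM20} J.-F.~Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \emph{Moduli of Langlands parameters}, arXiv:2009.06708.

\bibitem[EG21]{EG21} M.~Emerton and T.~Gee, \emph{``Scheme-theoretic images'' of morphisms of stacks}, Algebr. Geom. 8 (2021).

\bibitem[EG23]{EG23} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, Princeton University Press, 2023.

\bibitem[Fon85]{Fon85} J.-M.~Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\bZ$}, Invent. Math. 81 (1985).

\bibitem[FS21]{FS21} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GHS18]{GHS18} T.~Gee, F.~Herzig and D.~Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).

\bibitem[Hat14]{Hat14} S.~Hattori, \emph{Ramification theory and perfectoid spaces}, Compos. Math. 150 (2014).

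\bibitem[Kaz86]{Kaz86} D.~Kazhdan, \emph{Representations of groups over close local fields}, J. Analyse Math. 47 (1986).

\bibitem[Kis09]{Kis09} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[LH24]{LH24} S.~D.~Li-Huerta, \emph{Close fields and the local Langlands correspondence}, preprint, 2024.

\bibitem[LLHLM20]{LLHLM20} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, \emph{Local models for Galois deformation rings and applications}, arXiv:2007.05398.

\bibitem[LLHLM22]{LLHLM22} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, \emph{Extremal weights and a tameness criterion for mod $p$ Galois representations}, arXiv:2206.06442.

\bibitem[PR09]{PR09} G.~Pappas and M.~Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. 9 (2009).

\bibitem[Ser79]{Ser79} J.-P.~Serre, \emph{Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

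\bibitem[WE18]{WE18} C.~Wang-Erickson, \emph{Algebraic families of Galois representations and potentially semi-stable pseudodeformation rings}, Math. Ann. 371 (2018).

\bibitem[Win83]{Win83} J.-P.~Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[Zhu20]{Zhu20} X.~Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

\end{thebibliography}

\end{document}
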